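\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\lle}{\langle}
\newcommand{\rre}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\df}{def}

\title[The threshold for property (T) in the pentagonal model]{Random groups in the pentagonal model\\ acquire property $(\mathrm{T})$ at density $\frac{9}{25}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A random group in the $k$-gonal model at density $d$ has $n$ generators and $(2n-1)^{kd}$ random cyclically reduced relators of length $k$, where $n\to\infty$. We prove that for $k=5$ the sharp threshold for Kazhdan's property $(\mathrm T)$ is $d=\frac{9}{25}$. More generally, for every $k\equiv 1 \pmod 4$ we obtain property $(\mathrm T)$ at all densities above $\frac{5k+11}{20k}$.

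Above the threshold, five relators with a common prefix force a harmonic cocycle to violate Bessel's inequality. Below it, we construct an unbounded cocycle by embedding bounded pieces of the Cayley complex in Euclidean spaces and gluing the embeddings along non-backtracking galleries.
\end{abstract}

\maketitle

\section{Introduction}

This article determines the density at which Kazhdan's property $(\mathrm T)$ appears in the \emph{pentagonal model} of random groups. Recall that a finitely generated group has property $(\mathrm T)$ if and only if each of its affine isometric actions on a real Hilbert space has a fixed point \cite[Theorem 2.12.4]{BHV}.

Fix $k\geq 3$ and $d\in(0,1)$, and let $S=\{s_1,\ldots,s_n\}$. A \emph{random group in the $k$-gonal model at density $d$} is $\Gamma=\lle S|R\rre$, where $R$ is chosen uniformly among the sets of $\lfloor(2n-1)^{kd}\rfloor$ cyclically reduced words of length $k$. The pentagonal model is the case $k=5$. A statement holds \emph{asymptotically almost surely (a.a.s.)} if its probability tends to $1$ as $n\to\infty$. By Ashcroft and Roney-Dougal \cite{ARD}, the group $\Gamma$ is a.a.s.
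\begin{enumerate}[label=(\roman*)]
\item free if $d<\frac1k$,
\item infinite, hyperbolic and torsion-free if $d<\frac12$,
\item of order at most $2$ if $d>\frac12$.
\end{enumerate}

The problem of finding the sharp threshold for property $(\mathrm T)$ for each $k$ was put forward by Odrzyg\'o\'zd\'z \cite{Odr}. The threshold equals $\frac13$ for $k=3$ \cite{Zuk,KK} and for $k=6$ \cite{Odr}. For $k=4$, property $(\mathrm T)$ fails below $\frac38$ \cite{Odr} and holds above $\frac5{12}$ \cite{OO}. It holds above $\frac13$ when $3$ divides $k$ \cite{Mon}, and above $\frac1k\lceil\frac k3\rceil$ when $k\geq8$ \cite{Ash1}. For every $k$ it fails below $\frac1{2k}\lfloor \frac k2\rfloor$ \cite{Ash2}. In Gromov's density model, where $n$ is fixed and $k\to\infty$, the threshold is $\frac14$, by Ashcroft \cite{Ash2} and Oppenheim \cite{Opp}.

For $k=5$ these results leave the whole interval $[\frac15,\frac12]$ open. In particular, $5$ is one of the three lengths for which no density giving infinite Kazhdan groups was known in \cite{Ash1}. We settle this case.

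\begin{thm}\label{main}
A random group in the pentagonal model at density $d$ a.a.s.\ has property $(\mathrm T)$ if $d>\frac9{25}$, and a.a.s.\ does not have property $(\mathrm T)$ if $d<\frac9{25}$.
\end{thm}

So the pentagonal threshold is larger than both the triangular and the hexagonal one. Theorem~\ref{main} follows from the next two results.

\begin{thm}\label{upper}
Let $k\geq5$ and $k\equiv1\pmod4$. If $d>\frac{5k+11}{20k}$, then a random group in the $k$-gonal model at density $d$ a.a.s.\ has property $(\mathrm T)$.
\end{thm}

\begin{thm}\label{lower}
If $d<\frac9{25}$, then a random group in the pentagonal model at density $d$ a.a.s.\ has an affine isometric action on a Hilbert space whose cocycle $b$ satisfies $\|b(s_1^t)\|^2=t$ for all $t\geq0$.
\end{thm}

For $k\geq 9$ the bound in Theorem~\ref{upper} is below $\frac13$, so it improves on \cite{Ash1,Mon}. We do not know whether it is sharp for these $k$, and we make no claim at $d=\frac9{25}$.

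\subsection{Outline and main ideas}
Section~\ref{prelim} collects the results that we quote.

In Section~\ref{Tsec} we prove Theorem~\ref{upper}. As in \cite{Opp}, we test relators against a harmonic cocycle, and as in \cite{OO}, the spectral estimate concerns configurations of several overlapping relators. Take $k=5$. On average, a harmonic cocycle maps a relator to a pentagon with unit sides and right angles. Non-consecutive sides of such a pentagon have inner product $-\frac12$. If five relators begin with the same two letters, then their third sides are five orthonormal vectors, each having inner product $-\frac12$ with the common first side. This is impossible. There are about $n^{25d-8}$ such configurations, and the averaging works once this number exceeds $n$.

The rest of the article shows that there is no obstruction at lower densities. Earlier proofs of the failure of property $(\mathrm T)$ construct walls in the Cayley complex \cite{OW,MP,Odr,Ash2}. Like Mackay and Przytycki \cite{MP}, we group faces into \emph{tiles}, but we equip a tile with a right-angled Euclidean embedding rather than with walls. In Section~\ref{gluesec} we glue these embeddings by summing over \emph{galleries} of tiles, and we reduce Theorem~\ref{lower} to two propositions. The first, proved in Section~\ref{countsec}, implies that the galleries contributing to the sum are quasi-geodesics. The second, proved in Section~\ref{tilesec}, provides the tiles and their embeddings.

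\section{Preliminaries and notation}\label{prelim}

\subsection{Cocycles}
A \emph{cocycle} for an orthogonal representation $\pi$ of $\Gamma=\lle S|R\rre$ is a map $b$ with $b(gh)=b(g)+\pi(g)b(h)$. It is \emph{harmonic} if $\sum_{s\in S\cup S^{-1}}b(s)=0$. By Shalom's theorem \cite{Sha} (see also \cite{Opp}), a group $\Gamma$ without property $(\mathrm T)$ has a non-zero harmonic cocycle.

A kernel $\psi$ on $\Gamma\times\Gamma$ is \emph{of negative type} if $\psi(g,h)=\|f(g)-f(h)\|^2$ for a map $f$ to a Hilbert space. Averages of such kernels are of negative type. If $\psi$ is left-invariant, then $\psi(1,g)=\|b(g)\|^2$ for a cocycle $b$ \cite[Section 2.10 and Appendix C]{BHV}.

\subsection{Hyperbolicity}
For $k=5$ and $d<\frac12$ there is $c=c(d)>0$ such that a.a.s.\ every reduced van Kampen diagram $D$ satisfies $|\partial D|\geq c|D|$ \cite[Theorem 3.11]{ARD}. Hence the Cayley graph is hyperbolic with a constant depending only on $d$ \cite[III.H.2.9]{BH}. In a hyperbolic space, a path which is a quasi-geodesic on a sufficiently large scale is a global quasi-geodesic, and quasi-geodesics with the same ends are at bounded Hausdorff distance \cite[Chapter 3]{CDP}. All constants in these two statements depend only on the hyperbolicity and quasi-geodesic constants.

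\subsection{Random matrices}
Let $B$ be a sum of independent random $D\times D$ matrices, each equal to zero or to a matrix unit. Suppose that all row and column sums of $\mathbb EB$ are at most $\sigma^2$. The matrix Bernstein inequality \cite[Theorem 1.6]{Tro} gives
\begin{equation}\label{bern}
\mathbb P\big(\|B-\mathbb EB\|\geq t\big)\leq 2D\exp\left(-\frac{t^2/2}{\sigma^2+2t/3}\right).
\end{equation}
We write $I$ for the identity and $J$ for the all-ones matrix.

\section{Property $(\mathrm T)$ above the threshold}\label{Tsec}

In this section $k=4m+1$ and $N=2n$. Let $\Theta$ be the graph made of five oriented $k$-cycles $e^a_0e^a_1\cdots e^a_{4m}$, $1\leq a\leq5$, glued along their first $m+1$ edges. A \emph{star} is a labelling of $\Theta$ by $S\cup S^{-1}$ in which each of the five cycles reads a relator. A \emph{window} is a pair of edge-disjoint embedded paths of length $m$ in $\Theta$ with the same initial vertex.

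\begin{prop}\label{crit}
For each $m\geq1$ there is $\theta>0$ with the following property. Suppose that $\Gamma=\lle S|R\rre$ has a non-empty set of stars such that:
\begin{enumerate}[label=(\roman*)]
\item on each edge of $\Theta$, each letter has frequency between $(1-\theta)/N$ and $(1+\theta)/N$;
\item for each window, the frequencies of the pairs of words read along its two paths form an $N^m\times N^m$ matrix $B$ with $\|B-N^{-2m}J\|\leq\theta N^{-m}$.
\end{enumerate}
Then $\Gamma$ has property $(\mathrm T)$.
\end{prop}

\begin{proof}
Otherwise there is a harmonic cocycle with $\sum_s\|b(s)\|^2=N$. Each star maps $\Theta$ to the Cayley graph. Regard an edge of $\Theta$ as the function sending a star to the increment of $b$ along the image of that edge. Take inner products of these functions by averaging over the stars. By (i), $\|e\|^2=1+O(\theta)$ for every edge $e$.

Let $e,e'$ lie on the two paths of a window. Then
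\[
\lle e,e'\rre=\pm\sum_{u,u'}B(u,u')\lle f(u),f'(u')\rre,
\]
where $f$ and $f'$ have the form $u\mapsto\pi(u_1\cdots u_{i-1})b(u_i)$. Harmonicity gives $\sum_uf(u)=0$. Also $\sum_u\|f(u)\|^2=\sum_u\|f'(u)\|^2=N^m$. So $|\lle e,e'\rre|\leq\theta$ by (ii). This applies to $e^a_i,e^a_j$ at cyclic distance between $1$ and $2m-1$, and to $e^a_{2m},e^{a'}_{2m}$ for $a\neq a'$.

Fix $a$ and put $c_i=\lle e^a_i,e^a_{i+2m}\rre$, with indices modulo $k$. As $\sum_ie^a_i=0$, we have $c_i+c_{i-2m}=-1+O(\theta)$. Since $k$ is odd, $c_i=-\frac12+O(\theta)$. Therefore
\[
\Big\|2e^1_0+\sum_{a=1}^5e^a_{2m}\Big\|^2=4+5-10+O(\theta),
\]
which is negative for small $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
The assumption says that $kd>m+\frac45$. Choose $\nu\in(\frac45,1)$ with $m+\nu<kd$. Select each of the $N^k$ words of length $k$ independently with probability $N^{m+\nu-k}$. A.a.s.\ fewer than $|R|$ words are selected. So we can couple this choice with $R$ in such a way that a.a.s.\ all selected cyclically reduced words lie in $R$.

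For each prefix of length $m+1$ with exactly five selected extensions, order these at random. Keep the resulting star if all five are cyclically reduced. Different prefixes are independent. All labellings of $\Theta$ by five distinct cyclically reduced words are kept with the same probability, and they make up a proportion $1-O(1/N)$ of all labellings. Let $M$ be this probability times the number of all labellings. Then $M\sim\frac1{120}N^{m+\eta}$, where $\eta=5\nu-4>0$.

By Chernoff's bound and the symmetry between letters, a.a.s.\ there are $(1+o(1))M$ stars and (i) holds. For a window, let $B'$ be the matrix counting the stars with given labels on its paths. The entries of $N^{2m}M^{-1}\mathbb EB'$ lie in $[0,1]$ and have average $1-O(1/N)$. Using the Hilbert--Schmidt norm, we get $\|\mathbb EB'-MN^{-2m}J\|=O(MN^{-m-1/2})$. By \eqref{bern} with $\sigma^2=MN^{-m}$, a.a.s.\ $\|B'-\mathbb EB'\|=o(MN^{-m})$. This gives (ii), so Proposition~\ref{crit} applies.
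\end{proof}

\section{An unbounded cocycle below the threshold}\label{gluesec}

From now on $k=5$, $d<\frac9{25}$ and $\eps=9-25d$. Let $\cX$ be the Cayley complex, with faces indexed by $\Gamma\times R$.

The word \emph{bounded} means bounded in terms of $d$ alone. All finite sets of faces to which we apply a counting argument will have bounded size. Only finitely many such bounds occur, and we fix a constant $L$ exceeding all of them. We assume the isoperimetric inequality of Section~\ref{prelim} and the conclusion of the next lemma. Nothing else about $R$ is used.

\subsection{Sparsity and blocks}

\begin{lem}\label{sparse}
A.a.s.\ every set $F$ of at most $L$ faces has at least $\frac{16+\eps}5|F|$ edges not labelled by $s_1$.
\end{lem}

\begin{proof}
The expected number of sets of $j\leq L$ relators involving exactly $g$ generators other than $s_1$ is $O(n^{g-(5-5d)j})$. So a.a.s.\ we always have $g\geq(5-5d)j=\frac{16+\eps}5j$. Let $R_i$ be the set of relators which label at least $i$ faces of $F$. A generator occurring in $R_i$ labels at least $i$ edges of $F$. Now sum the inequalities for $R_1,R_2,\ldots$.
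\end{proof}

A cycle of bounded length $\ell$ in $\cX$ is the boundary modulo $2$ of a bounded set $F$ of faces. This set has at most $(5|F|+\ell)/2$ edges, so $7|F|<5\ell$. Also $|F|\equiv\ell\pmod 2$. Thus $\cX$ has no loops or double edges, and every face is an embedded pentagon.

We shall repeatedly merge bounded pieces of $\cX$ according to a local $\Gamma$-invariant rule. To do this invariantly, give each set of faces of bounded diameter an independent Poisson clock, and perform the corresponding merge when the clock rings, if the rule permits it. The process has finite range and each cell takes part in boundedly many merges. So it stabilizes locally, and almost surely no permitted merge remains in the limit. All other choices are made using independent uniform labels on the vertices. Every object constructed below is then random with a $\Gamma$-invariant law.

The first use of this procedure hides the densest parts of $\cX$. We partition the edges into connected subgraphs, called \emph{blocks}. Initially each edge is a block and all faces are \emph{free}. For a set $U$ of free faces, the \emph{blocks of $U$} are those containing an edge of $U$. We put
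\[
\delta(U)=5\cdot\#\{\text{blocks of }U\}-16|U|.
\]
This is a version of the cancellation of \cite{MP,Odr}, which we use in the manner of Hrushovski's predimension \cite{Hru}.

Suppose that $U$ is non-empty and connected through its blocks, $|U|\leq5/\eps$, and $\delta(U)\leq5$. We then merge the blocks of $U$ into one block, which \emph{absorbs} the faces of $U$; these cease to be free. Inductively, a block with $e$ edges and $f$ absorbed faces satisfies $5e-16f\leq5$. By Lemma~\ref{sparse}, $f\leq5/\eps$, and each $s_1$-edge remains a block by itself. Let $e_1(\cdot)$ count the blocks which are $s_1$-edges. In the limit, every non-empty bounded set $U$ of free faces satisfies
\begin{equation}\label{six}
\delta(U)\geq\eps|U|+5e_1(U)\qquad\text{and}\qquad\delta(U)\geq6.
\end{equation}
The first inequality is Lemma~\ref{sparse} for $U$ together with the faces absorbed by its blocks. If the second failed, a component of $U$ could still be merged.

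From now on \emph{face} means free face. By \eqref{six}, a face has five distinct blocks and $\delta=9$. Adding to $U$ a face which shares $j$ blocks with $U$ changes $\delta$ by $9-5j$. A bounded set with $\delta\leq9$ has at most $9/\eps$ faces, so sizes will not accumulate in later merges.

\subsection{The incidence graph}
Let $\cG$ be the bipartite graph joining each block to its vertices. It is quasi-isometric to the Cayley graph, with bounded constants. The \emph{length} of a path between two blocks is half its number of edges, and $|ZZ'|$ denotes the resulting distance. Blocks at distance $1$ are \emph{adjacent}, and two adjacent blocks form a \emph{corner}.

Chains in $\cG$ are taken modulo $2$. The blocks of a chain are those incident to its edges. Replacing each edge $vw$ of a block $Z$ by the path $vZw$ defines the boundary $\partial F$ of a set of faces as a cycle in $\cG$. Absorbed faces have zero boundary. So, by the isoperimetric inequality, every bounded cycle in $\cG$ is the boundary of a bounded set of free faces.

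\begin{lem}\label{geom}
Let $U\neq\emptyset$ and $\delta(U)\leq9$.
\begin{enumerate}[label=(\alph*)]
\item If $F\neq\emptyset$, then $\partial F$ has at least five blocks, with equality only if $|F|=1$.
\item A cycle with at most one block outside $U$ is the boundary of a subset of $U$.
\item Two blocks of $U$ containing a vertex $v$ are joined by a sequence of blocks containing $v$, in which consecutive blocks belong to a common face of $U$.
\item If $U'$ is disjoint from $U$ and $\delta(U')\leq9$, then $U$ and $U'$ share at most two blocks. If they share two, these form a corner.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $\partial F$ has $c$ blocks, then $F$ has at most $(5|F|+c)/2$ blocks. By \eqref{six}, $5c\geq12+7|F|$. So $c>5$ when $|F|\geq2$.

(b) Write the cycle as $\partial F$ and suppose that $F'=F\setminus U$ is non-empty. Then $\partial F'$ has at least four blocks in $U$ and at most one outside. So $F'$ has at most $(5|F'|-3)/2$ blocks outside $U$. This gives $\delta(U\cup F')<6$, a contradiction.

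(c) By \eqref{six}, $U$ is connected through its blocks. Fix an equivalence class of blocks at $v$, and count modulo $2$ the edges of a chain between $v$ and this class. The count vanishes on each corner of a face of $U$. Suppose that $Z$ is in the class and $Z'\ni v$ is not. Join $Z$ to $Z'$ by a path made of such corners, and close it by $Z'vZ$. The resulting cycle has count $1$, contradicting (b).

(d) The first claim follows from \eqref{six}. Join the two shared blocks $X,Y$ by paths $p,p'$ through the blocks of $U,U'$ respectively. By (b) applied to $U\cup U'$, we have $p+\partial F=p'+\partial F'$ with $F\subseteq U$ and $F'\subseteq U'$. This chain joins $X$ to $Y$ and has no other blocks.
\end{proof}

By (a), two blocks at distance at most $2$ are joined by a unique geodesic. If the distance is $2$, we call its third block the \emph{middle block}. By (b), if both blocks belong to $U$, so does the middle block.

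\subsection{Tiles and their realizations}

\begin{defin}
A \emph{tile} is either one face, called a \emph{single}, or a set $T$ of faces with $\delta(T)\leq8$ such that $\delta(T')\geq\delta(T)$ for every non-empty $T'\subseteq T$. Its \emph{defect} is $\df T=9-\delta(T)\in\{0,1,2,3\}$.

A bounded family of at least two disjoint tiles is \emph{mergeable} if its union $U$ satisfies $\delta(U)\leq8$ and $\delta(U)\leq\delta(T)$ for each member $T$.
\end{defin}

Two disjoint tiles form a mergeable family exactly when they share two blocks. If a tile $T$ has a face in common with a set $U$, then
\begin{equation}\label{submod}
\delta(U\cup T)=\delta(U)+\delta(T)-\delta(U\cap T)-5j\leq\delta(U),
\end{equation}
where $j$ counts the common blocks of $U$ and $T$ which are not blocks of $U\cap T$.

For a block $Z$, let $H_Z$ be a Euclidean space with orthonormal basis $(\epsilon_v)_{v\in Z}$. To an oriented edge $vw$ of $Z$ assign the unit vector $\xi_{vw}=(\epsilon_w-\epsilon_v)/\sqrt2$.

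\begin{defin}
A \emph{realization} of a set $T$ of faces is a Euclidean space containing an isometric copy of $H_Z$ for each block $Z$ of $T$, such that:
\begin{itemize}
\item the vectors $\xi_e$ sum to zero around each face of $T$;
\item the spaces of adjacent blocks are orthogonal.
\end{itemize}
\end{defin}

\subsection{Gluing along galleries}
A family $\cU$ of disjoint tiles is \emph{separated} if any two members share at most one block, and either $\cU$ covers all faces or its union is bounded with $\delta\leq8$. Fix a separated family $\cU$.

A \emph{gallery} of length $r\geq1$ is a sequence $Z_0,T_1,Z_1,\ldots,T_r,Z_r$, where $T_i\in\cU$, $T_i\neq T_{i+1}$, and $Z_{i-1},Z_i$ are blocks of $T_i$ with $|Z_{i-1}Z_i|\geq2$. The blocks $Z_i$ are its \emph{joints}, and $Z_0,Z_r$ are its \emph{ends}. The tile $T_i$, taken with its two joints, is a \emph{step}.

Suppose that the non-single tiles are realized. A \emph{system of couplings} consists of the following data.
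\begin{itemize}
\item A finite probability space $\Omega_Z$ for each block $Z$.
\item For each non-single $T$, a coupling of the spaces $\Omega_Z$ of its blocks.
\item For each single $P$ and each edge $vw$ of $P$, lying in a block $Z$, a partition of $\Omega_Z$ into two events $A(P,Z,v)$ and $A(P,Z,w)$ of probability $\frac12$.
\item For each path $ZvYv'Z'$ in the boundary of a single $P$, a coupling of the restrictions of the two measures to $A(P,Z,v)$ and $A(P,Z',v')$.
\end{itemize}
Put $\mathcal H_Z=H_Z\otimes L^2(\Omega_Z)$. To a step $Z,T,Z'$ assign an operator $c\otimes M\colon\mathcal H_Z\to\mathcal H_{Z'}$ as follows. If $T$ is not a single, then $c$ is the orthogonal projection in the realization, and $M$ is the conditional expectation. If $T$ is a single, with coherently oriented edges $e$ in $Z$ and $e'$ in $Z'$, then $ch=-\lle h,\xi_e\rre\xi_{e'}$. In this case $M$ restricts a function to $A(T,Z,v)$, takes its conditional expectation on $A(T,Z',v')$, and extends it by zero. The \emph{weight} of a gallery is the composition of the operators of its steps.

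The next lemma uses the continuity argument of Watanabe and Fukumizu \cite[Section 3.4]{WF}, which is based on an identity of Ihara--Bass type.

\begin{lem}\label{glue}
Suppose that any two blocks are joined by only finitely many galleries of non-zero weight. Let $K$ be the identity plus the sum of all weights, viewed as a bilinear form on the algebraic direct sum of the spaces $\mathcal H_Z$. Then $K$ is positive semidefinite. For each face $P$ of a tile of $\cU$, the vector $\sum_{e\in\partial P}\xi_e\otimes1$ lies in its kernel.
\end{lem}

\begin{proof}
Each value of $K$ involves finitely many tiles, so we may assume that there are only finitely many. Let $C_T$ be the sum of the operators of all steps through $T$. We claim that $I+C_T\geq0$ and that $I+C_T$ kills the vector of each face of $T$. For a non-single, $I+C_T$ is the Gram operator of the realization tensored with the coupling. For a single, it is a direct sum of an identity and five operators $\left(\begin{smallmatrix}I&-M^*\\-M&I\end{smallmatrix}\right)$, where $M$ is a conditional expectation. The claim follows in both cases.

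Define $K(t)$ by multiplying each weight by $t^r$, where $r$ is the length. It is a symmetric matrix, polynomial in $t$. Let $K_T$ be the contribution of the galleries whose last tile is $T$. Then
\[
K(t)=I+\sum_TK_T,\qquad K_T=tC_T\big(K(t)-K_T\big),\qquad K(t)=(I+tC_T)\big(K(t)-K_T\big).
\]
For $0\leq t<1$ it follows that
\[
\Big(I-\sum_TtC_T(I+tC_T)^{-1}\Big)K(t)=I.
\]
So $K(t)$ is invertible on $[0,1)$, and $K(0)=I$. Hence $K(1)\geq0$. Finally, the range of $K(1)$ lies in that of $I+C_T$, so $\ker(I+C_T)\subseteq\ker K(1)$.
\end{proof}

\subsection{Forbidding fans}
A gallery can turn back by running around a face. We now choose the couplings so that certain galleries of this kind have weight zero.

\begin{defin}
For $r\in\{3,4\}$, a gallery of length $r$ is an \emph{$r$-fan} if there is a face $Q$, its \emph{centre}, with consecutive vertices $v_0,\ldots,v_4$ such that $v_i\in Z_i$ for $0\leq i\leq r$.
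\end{defin}

In a fan, the block $Y_i$ of the edge $v_{i-1}v_i$ is the middle block of $Z_{i-1},Z_i$, so it belongs to $T_i$. By \eqref{six}, $Q$ lies in a tile of $\cU$. As $\cU$ is separated, this tile differs from all $T_i$ and no joint is one of its blocks. The ends of a $4$-fan are at distance $2$. The ends of a $3$-fan are at distance $3$. Indeed, otherwise the path through the other two blocks of $Q$ would close up to the boundary of a face, by Lemma~\ref{geom}(a). That face would lie in the tile of $Q$ and have $Z_0$ as a block.

If an outer tile of a fan is a single, then its step is determined by the tile and the neighbouring step.

Two $3$-fans of singles are \emph{rivals} if they have the same middle step and exactly one common outer tile. Their centres are distinct, since otherwise the two remaining outer tiles would share two blocks. The centres have $Y_2$ and one of $Y_1,Y_3$ in common, so they lie in the same tile.

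\begin{defin}
A $3$-fan whose outer tiles are singles is \emph{forbidden} if either
\begin{enumerate}[label=(\roman*)]
\item its middle tile is a single and it has no rival, or
\item its middle tile is not a single, its centre is a single, and it is part of a $4$-fan.
\end{enumerate}
A gallery is \emph{admissible} if it contains no forbidden fan.
\end{defin}

\begin{lem}\label{memory}
There is a system of couplings for which every non-admissible gallery has weight zero.
\end{lem}

\begin{proof}
Let $\Omega_Z$ consist of independent fair coins, one for each single having $Z$ as a block. The coin of $P$ selects an endpoint of the edge of $P$ in $Z$, and this defines the events $A(P,Z,\cdot)$. It suffices to choose the coupling in the middle step of each forbidden fan so that exactly one of $A(T_1,Z_1,v_1)$ and $A(T_3,Z_2,v_2)$ occurs. Call this a \emph{constraint} between $T_1$ and $T_3$.

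For a step through a single, the constraints form a matching, so they can be satisfied.

Let $T$ be a non-single. Consider the graph of constraints on the singles which share a block with $T$. It suffices to show that in each component the constraints are consistent and the singles meet $T$ in distinct blocks. We can then use one independent fair coin for each component.

Suppose that all constraints of a component have the same centre $Q$. The component is then bipartite, with one side for each endpoint of the edge of $Q$ in its common block with $T$. So the constraints are consistent. Singles on the same side share a block of $Q$, so they meet $T$ in distinct blocks. Singles on opposite sides meet $T$ in blocks at distance $2$.

Otherwise there are forbidden fans $(P,T,P')$ and $(P,T,P'')$ with distinct centres $Q',Q''$. Let $Z$ be the common block of $P$ and $T$. The centres meet $T$ in blocks adjacent to $Z$. These blocks are distinct, as otherwise $Q'$ and $Q''$ would also share a block of $P$. They are the middle blocks between $Z$ and the blocks in which $P',P''$ meet $T$. So the five singles $P,Q',Q'',P',P''$ meet $T$ in five distinct blocks.

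Add these singles to $T$ in the given order. The result has $\delta\leq\delta(T)+4-4\leq8$, so by \eqref{six} each single shares with its predecessors only the blocks prescribed by the two fans. A tile extending the first fan contains a fourth block of $Q'$, so it is new, and adding it lowers $\delta$. The same then holds for the second fan. We reach $\delta\leq6$, so no further tile shares two blocks with the union. Also, the two extending tiles share no block with $T$.

Consequently, any constraint involving one of the five singles has its centre and both outer tiles among them. The only possible constraints besides $PP'$ and $PP''$ are $Q'Q''$, if the centres meet $P$ in different blocks, and $P'Q''$, $P''Q'$ otherwise. In both cases we get a forest, so the constraints are consistent.
\end{proof}

\subsection{Construction of the cocycle}
Theorem~\ref{lower} now rests on the following two propositions. Note that a partition into tiles with no mergeable subfamily is separated.

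\begin{prop}\label{straight}
Let $\cU$ be a partition of the faces into tiles with no mergeable subfamily. Then an admissible gallery of bounded length $r$ has distinct ends. Every simple path $\gamma$ in $\cG$ of bounded length $\ell$ between these ends satisfies
\begin{equation}\label{slope}
\eps r+5e_1(\gamma)\leq4\ell+1.
\end{equation}
\end{prop}

\begin{prop}\label{partition}
There is a random partition of the faces into realized tiles, with $\Gamma$-invariant law, which has no mergeable subfamily.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{lower}, using Propositions~\ref{straight} and~\ref{partition}]
Take the partition from Proposition~\ref{partition} and the couplings from Lemma~\ref{memory}. Tiles have bounded diameter. So \eqref{slope}, applied to geodesics, shows that admissible galleries are local quasi-geodesics in $\cG$, with constants independent of the scale. Hence they are global quasi-geodesics with bounded constants. In particular, none has equal ends, and only finitely many join two given blocks. Lemma~\ref{glue} provides a form $K$ which restricts to the given inner product on each $\mathcal H_Z$.

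Let $E_t$ be the edge from $s_1^{t-1}$ to $s_1^t$. These edges also form a quasi-geodesic with bounded constants. To see this, let $t$ be bounded, suppose that $E_1,\ldots,E_t$ are distinct, and close this path by a geodesic of length $g$. The resulting cycle bounds modulo $2$ a set $F$ of faces of $\cX$, possibly absorbed. The cycle has at least $t-g$ edges labelled $s_1$ and at most $g$ others. So $F$ has at most $(5|F|-t+2g)/2$ edges not labelled $s_1$, and Lemma~\ref{sparse} gives $t\leq2g$. Taking $g=0$ shows that the edges are indeed distinct. The local-to-global principle now applies.

We claim that no admissible gallery joins $E_0$ to $E_t$ with $t>0$. Otherwise each $E_j$ with $0\leq j\leq t$ is within a bounded distance $D$ of a joint. Fix a bounded $t_0$ with $|E_0E_{t_0}|>6D$. If $t\leq t_0$, then \eqref{slope} for the path $E_0,\ldots,E_t$ gives $5(t+1)\leq4t+1$, which is false. If $t>t_0$, choose a joint $Z$ within $D$ of $E_{t_0}$. Extract a simple path $\gamma$ from $E_0,\ldots,E_{t_0}$ followed by a geodesic to $Z$. Then $e_1(\gamma)\geq\ell+1-D$. Applying \eqref{slope} to the part of the gallery ending at $Z$, we get $\ell\leq5D$. So $|E_0E_{t_0}|\leq6D$, a contradiction. The same argument applies to any two of the edges $E_i$.

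For $g,h\in\Gamma$, let $\xi(g,h)$ be the sum of $\xi_e\otimes1$ along an edge path from $g$ to $h$. Modulo $\ker K$ it does not depend on the path, since the sum around an absorbed face is already zero. The kernel
\[
\psi(g,h)=\mathbb E\,K\big(\xi(g,h),\xi(g,h)\big)
\]
is finite, left-invariant and of negative type. By the claim, the vectors of the edges $E_i$ are orthonormal for $K$. Hence $\psi(1,s_1^t)=t$.
\end{proof}

\section{Counting along galleries}\label{countsec}

In this section we prove Proposition~\ref{straight}. Throughout, $\cU$ is a separated family and galleries have bounded length.

\subsection{Taut galleries and their fillings}
An admissible gallery is \emph{taut} if
\begin{itemize}
\item $|Z_iZ_j|\geq3$ whenever $j-i\geq2$ and $(i,j)\neq(0,r)$, and
\item no shorter admissible gallery in $\cU$ has ends at distance at most $1$.
\end{itemize}
A \emph{cap} is a taut gallery with $r\geq2$ and $|Z_0Z_r|\leq2$.

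The tiles of a taut gallery are distinct. Indeed, let $T_i=T_j$ with $i<j$. As $\cU$ is separated, $j\geq i+3$. Then $|Z_iZ_{j-1}|\geq3$, so $T_j$ is not a single. Thus $Z_i,T_{i+1},\ldots,T_j,Z_i$ is a shorter admissible gallery with equal ends, a contradiction.

Fix a taut gallery and a simple path $\gamma$ of bounded length $\ell$ between its ends. For a cap, we always take $\gamma$ to be the geodesic. If $\cU$ is finite, we consider only caps.

Join $Z_{i-1}$ to $Z_i$ by a path $p_i$ through the blocks of $T_i$, and write $\gamma+\sum p_i=\partial F$. The faces of $F$ lie in tiles of $\cU$, by Lemma~\ref{geom}(b) in the finite case. Remove the faces of $T_i$ from $F$ and add their boundaries to $p_i$. Now each $p_i$ is a chain, and it is an arc of the boundary if $T_i$ is a single.

The steps and the faces of $F$ are called \emph{objects}. The \emph{contacts} of a step are the blocks of $p_i$ other than $Z_{i-1},Z_i$. The contacts of a face are its five blocks. Every step has a contact. A step is \emph{short} if it has exactly one contact $Y_i$, and \emph{long} otherwise. For a short step, $p_i$ is the geodesic through $Y_i$.

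A block is \emph{anchored} if it is a joint or lies on $\gamma$. Since the chains sum to zero, a non-anchored contact is a contact of at least two objects. A short step is a \emph{petal} of $Q\in F$ if its contact is non-anchored and $Q$ is the only other object with this contact. The edge of $Q$ in this block then joins the two joints of the petal.

\begin{lem}\label{petals}
\begin{enumerate}[label=(\alph*)]
\item The contact of a short step is not a contact of another step.
\item If $r\geq3$, two petals whose edges have a common vertex are consecutive steps, and that vertex lies in their common joint.
\item Suppose that the gallery is not a $4$-fan. Then each $Q\in F$ has at most three petals. If it has three, and no anchored contact, they form a $3$-fan with centre $Q$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Suppose that $Y_i$ is a contact of $T_j$, say with $j>i$. As $\cU$ is separated, $j\geq i+2$. The block $Y_i$ is adjacent to $Z_{i-1}$ and $Z_i$. So tautness gives $|Y_iZ_{j-1}|\geq2$ and $|Y_iZ_j|\geq2$. Hence $T_j$ is not a single, and $Z_i,T_{i+1},\ldots,T_j,Y_i$ is a shorter admissible gallery with adjacent ends. This is a contradiction.

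(b) The two joints at this vertex have the same index, or indices $0$ and $r$. In the second case $|Z_1Z_r|\leq2$, so $r\leq2$.

(c) By (b), petals on three or four consecutive edges of $Q$ form a fan. A $4$-fan inside a taut gallery is the whole gallery. It remains to exclude three petals which are not consecutive on $Q$. In that case each vertex of $Q$ lies in a joint of a petal. Along each of the other two edges, the two joints are at distance $2$ and the middle block is non-anchored. So these joints are not the two ends, and their indices differ by $1$. The index then changes by $\pm1$ along all five edges of $Q$, which is impossible.
\end{proof}

\subsection{The main estimate}
Assume that the gallery is not a $4$-fan. Suppose that $Q\in F$ has no anchored contact and has three petals, all singles. Their fan is not forbidden, so it has a rival. Choose the centre of a rival and call it the \emph{companion} of $Q$. It lies in the tile of $Q$ and contains the contacts of two petals of $Q$, so it is not in $F$.

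Let $V$ be the union of the steps, $F$ and the companions. Define $\delta(V;\gamma)$ as $\delta(V)$ plus $5$ for each block of $\gamma$ which is not a block of $V$.

\begin{lem}\label{count}
We have $\ell\geq2$ and $\delta(V;\gamma)\leq4\ell+1$.
\end{lem}

\begin{proof}
Let $h_0$ be the number of interior blocks of $\gamma$ which are joints. There are $r+\ell-h_0$ anchored blocks. Let $E$ be the total number of contacts of all objects, and $n_0$ the number of distinct non-anchored blocks among them. Count separately the blocks of each step which are neither its joints nor its contacts. Before the companions are added, this gives the upper bound
\begin{equation}\label{raw}
5(\ell-h_0)+\sum_{i=1}^r(4-\df T_i)+9|F|-5(E-n_0).
\end{equation}
A face which is the companion of $t$ faces shares at least $2t$ blocks with the rest. So adding it lowers the bound by at least $t$.

We distribute the last term of \eqref{raw} among the objects. An object pays $5$ for an anchored contact. For a non-anchored contact, a short step pays $4$, a face pays $1$ if this is the contact of one of its petals, and in all other cases the object pays $\frac52$. By Lemma~\ref{petals}(a), a non-anchored block which is a contact of $t\geq2$ objects collects at most $5(t-1)$, with equality only for $t=2$.

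The \emph{value} of a step is $4-\df T_i$ minus its payments. The value of a face is $9$ minus its payments, and minus $1$ more if it has a companion. Finally, transfer the term $-\df T_i$ of each petal to its face. Then
\begin{equation}\label{values}
\delta(V;\gamma)\leq5(\ell-h_0)+\sum\text{values}.
\end{equation}
An object with $h$ anchored contacts has value at most
\begin{equation}\label{table}
\begin{cases}
-h&\text{for a short step,}\\
-1-\frac52h&\text{for a long step,}\\
-\frac72+\frac32j-\frac52h&\text{for a face with $j\leq3$ petals.}
\end{cases}
\end{equation}
The last expression exceeds $-h$ only for $j=3$ and $h=0$, when it equals $1$. But then the face has a companion or a non-single petal, so its value is at most $0$.

Thus every value is at most $-h$. Each interior block of $\gamma$ is a joint or a contact. So \eqref{values} is at most $4\ell+1$, and \eqref{six} forces $\ell\geq2$.
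\end{proof}

\subsection{Caps}
In a family of tiles, call a block \emph{shared} if it belongs to at least two members.

\begin{lem}\label{caps}
The ends of a cap are at distance exactly $2$. Let $Y$ be their middle block. Either $\cU$ has a proper mergeable subfamily, or the steps belong to a mergeable family $\cW\subseteq\cU$, with union $W$, having the following properties.
\begin{enumerate}[label=(\roman*)]
\item The ends are not shared in $\cW$. Each member which is not a step has at least four shared blocks.
\item Suppose that $\delta(W)\geq7$. Then each step has at most three shared blocks, only consecutive steps have a common block, and some step is a single. Moreover, $Y$ is not a block of $T_1$, and the vertex $Y\cap Z_r$ lies in a block of $T_r$ adjacent to $Z_{r-1}$.
\item If $\delta(W)=8$, then the cap is a $4$-fan with at least two single steps, and $\cW$ consists of the steps and the tile of the centre. The shared blocks are $Z_1,Z_2,Z_3,Y_1,\ldots,Y_4$.
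\end{enumerate}
\end{lem}

\begin{proof}
\textbf{Case 1: the cap is a $4$-fan.} Let $\cW$ consist of the steps and the tile $T$ of the centre $Q$. Let $D$ be the sum of the five defects. The seven blocks listed in (iii) give $\delta(W)\leq10-D$. If at least two of the five tiles are not singles, then $\cW$ is mergeable. By \eqref{six} there is no other sharing of blocks, and (i)--(iii) follow.

Suppose that at most one of the five tiles is not a single. If $Q$ were a single, one of the two $3$-fans in the cap would be forbidden. So $T$ is not a single, all steps are singles, and both $3$-fans have rivals. Let $P,P'$ be the new outer tiles of these rivals. Each contains a joint and a block of $T$ which is not a block of $Q$. Hence $P,P'\notin\cW$, and $\delta(W\cup P)\leq\delta(T)$. So $\cW\cup\{P\}$ is mergeable.

It is a proper subfamily of $\cU$, because $P\neq P'$. Indeed, $P$ shares only two blocks with $W$. If $P=P'$, these are $Z_2$ and a block $B$ of $T$. The centres of the rivals then have the blocks $Y_1,Y_2,B$ and $B,Y_3,Y_4$. Together with $Q$ they form a set with $\delta\leq2$, contradicting \eqref{six}.

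\textbf{Case 2: the cap is not a $4$-fan.} By Lemma~\ref{count}, $\ell=2$. So no two joints meet, and $Y$ is not a joint.

No short step has an anchored contact. Such a contact would be $Y$. An interior joint would then be within distance $2$ of both ends, so $r=2$. But then $T_1$ and $T_2$ would share both $Z_1$ and $Y$.

We claim that the objects with contact $Y$ have total value at most $-3$, even if we ignore their other anchored contacts. By \eqref{table}, this is clear unless there is just one such object and it is a face $Q$ with three petals. In that case the edge of $Q$ in $Y$ joins $Z_0$ to $Z_r$. The other four edges form a path whose vertices all lie in joints, and three of them are edges of petals. The block of the fourth is not a joint, as otherwise a neighbouring petal would share two blocks with $Q$. So the two joints along this edge are consecutive too. No joint contains two vertices of $Q$, by Lemma~\ref{geom}(a). Hence the cap is a $4$-fan, contrary to assumption.

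By \eqref{values}, $\delta(V)\leq7$. Let $\cW$ consist of the tiles meeting $V$. By \eqref{submod}, $\delta(W)\leq\delta(V)$. Any further anchored contact would lower the bound by at least $\frac32$, so no joint is a contact. Any coincidence of blocks not accounted for above would lower it by $5$. So the ends are not shared, and each shared block of a step is one of its joints or contacts. If $T\in\cW$ is not a step, then $\partial(F\cap T)$ has at least five blocks. Those other than $Y$ are contacts of objects outside $T$. This proves (i). If $\delta(W)=6$, then $\cW$ is mergeable and we are done.

Suppose that $\delta(W)=7$, so that all the estimates are equalities. Then all steps are short and have defect at most $1$, and each non-anchored contact belongs to exactly two objects. At $Y$ there is either one face with two petals or two faces with three petals each, and these petals are singles. Every other face of $F$ has three petals. As $Z_r$ is not a contact, $p_r$ and $\gamma$ reach it through the same vertex. Together with Lemma~\ref{petals}(a), this gives (ii).

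For mergeability it remains to show that $\delta(T)\geq7$ when $T\in\cW$ is not a step. Equality in \eqref{submod} gives $\delta(T)=\delta(T\cap V)$. Each face of $F$ has at most two blocks in common with other faces of $F$, each with exactly one of them. Each companion lowers $\delta$ by exactly $1$. So if $|T\cap F|=j$, then $\delta(T\cap V)\geq8$ for $j=1$, and $\delta(T\cap V)\geq 9j-5j-j$ in general. The value $6$ could occur only for two faces with two common edges and three petals each. These six petals would lie along a closed path, contradicting Lemma~\ref{petals}(b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{straight}]
By Lemma~\ref{caps} there are no caps. By induction on the length, every admissible gallery is taut, is not a $4$-fan, and has ends at distance at least $2$. By \eqref{six}, $\delta(V;\gamma)\geq\eps r+5e_1(\gamma)$. Now apply Lemma~\ref{count}.
\end{proof}

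\section{Realizing the tiles}\label{tilesec}

In this section we prove Proposition~\ref{partition}. In a realization, let $\Pi_q$ denote the orthogonal projection onto the sum of the spaces of the blocks containing the vertex $q$. A realization of $T$ is \emph{clean} if the spaces of two blocks at distance $2$ are orthogonal unless these blocks belong to a common face of $T$.

\subsection{Attaching along a corner}
Let $T$ be realized, with $\delta(T)\leq9$, and let a face $P\notin T$ share a corner $X,Y$ with $T$. Name the vertices of $P$ consecutively $p,v,q,s,t$, with $pv$ in $X$ and $vq$ in $Y$. Call $p,q$ the \emph{branch vertices}. Write $x,y,z,u,w$ for the vectors of $pv,vq,qs,st,tp$, and $Z_z,Z_u,Z_w$ for the three new blocks.

By Lemma~\ref{geom}(c), the new blocks meet blocks of $T$ only at $q\in Z_z$ and $p\in Z_w$. So to extend the realization it suffices to find unit vectors $z,w$ with
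\begin{equation}\label{need}
\Pi_qz=\Pi_pw=0,\qquad\lle z,x\rre=\lle w,y\rre=\lle z,w\rre=-\tfrac12,
\end{equation}
where the projections refer to $T$. Then $u=-(x+y+z+w)$ is a unit vector orthogonal to $z$ and $w$. The rest of the space of each new block is always placed orthogonally to everything else. The same recipe realizes one face.

\begin{lem}\label{attach}
Let $\alpha=\Pi_qx$ and $\beta=\Pi_py$. The realization extends to $T\cup P$ in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\item $\|\alpha\|^2,\|\beta\|^2\leq\frac12$ and $\lle\alpha,\beta\rre\leq0$;
\item $\|\alpha\|^2,\|\beta\|^2\leq\frac14$;
\item $\|\alpha\|^2\leq\frac19$ and $\|\beta\|^2\leq\frac13$.
\end{enumerate}
The projections of $z,w$ to the original space can be taken to be
\[
z_0=-\frac{x-\alpha}{2(1-\|\alpha\|^2)},\qquad w_0=-\frac{y-\beta}{2(1-\|\beta\|^2)}.
\]
\end{lem}

\begin{proof}
The vectors $z_0,w_0$ satisfy the linear conditions in \eqref{need}. We have $\|z_0\|^2=\frac1{4(1-\|\alpha\|^2)}$, and similarly for $w_0$. Since $x\perp y$, $x\perp\beta$ and $y\perp\alpha$,
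\[
\lle z_0,w_0\rre=\frac{\lle\alpha,\beta\rre}{4(1-\|\alpha\|^2)(1-\|\beta\|^2)}.
\]
We can complete $z_0,w_0$ by vectors in a new orthogonal plane provided that
\[
\big|\tfrac12+\lle z_0,w_0\rre\big|\leq\sqrt{(1-\|z_0\|^2)(1-\|w_0\|^2)}.
\]
In case (i), $\|z_0\|^2,\|w_0\|^2\leq\frac12$, so the left side is at most $\frac12$ and the right side is at least $\frac12$. In case (ii) the corresponding bounds are $\frac{11}{18}<\frac23$. In case (iii) they are $0.59<0.67$.
\end{proof}

\begin{lem}\label{amalgam}
Let disjoint realized tiles $T,T'$ share a corner $X,Y$. Suppose that $T$ is clean and that this corner is not contained in a face of $T$. Glue the two spaces along $H_X\oplus H_Y$, with orthogonal complements. The result is a realization of $T\cup T'$.
\end{lem}

\begin{proof}
Let $B,B'$ be adjacent blocks of $T,T'$, both different from $X$ and $Y$. By Lemma~\ref{geom}(c), their common vertex lies in $X$ or $Y$, say in $Y$. Then $B$ is adjacent to $Y$. It is either adjacent to $X$, or at distance $2$ from $X$ with middle block $Y$. In the second case $B$ and $X$ are not in a common face of $T$. So $H_B\perp H_X\oplus H_Y$, and hence $H_B\perp H_{B'}$.
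\end{proof}

\subsection{Small tiles}
Start with the partition into singles, and merge two tiles whenever they share two blocks. Each resulting set has $\delta(T)=10-|T|$, so it has at most four faces. A subset with $j$ faces has $\delta\equiv-j\pmod5$, hence $\delta\geq10-j$. So these sets are tiles. We call the members of the limiting partition \emph{small tiles}. Two faces sharing two blocks form a \emph{pair}.

\begin{lem}\label{pair}
A pair has a clean realization in which condition (i) of Lemma~\ref{attach} holds for every face sharing a corner with the pair.
\end{lem}

\begin{proof}
Use the notation above, with subscripts, for the faces $P_1,P_2$ and their common corner. The numbers $\Phi=\lle x_1,x_2\rre$ and $\Psi=\lle y_1,y_2\rre$ belong to $\{\frac12,1\}$. We have $\Phi=1$ exactly when $p_1=p_2$, and $\Psi=1$ exactly when $q_1=q_2$. Put $a=(\Phi+\Psi-1)/2$.

Let $z_i=-\frac12x_i+\tilde z_i$ and $w_i=-\frac12y_i+\tilde w_i$, with the new vectors orthogonal to $H_X\oplus H_Y$. We require that $z_i,w_i$ be unit vectors and that
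\[
\lle z_1,z_2\rre=\lle w_1,w_2\rre=0,\qquad\lle z_i,w_i\rre=-\tfrac12,\qquad\lle z_1,w_2\rre=\lle z_2,w_1\rre=a.
\]
Under the exchange of indices, the required Gram matrix of the new vectors splits into
\[
\begin{pmatrix}(3\mp\Phi)/4&-\frac12\pm a\\-\frac12\pm a&(3\mp\Psi)/4\end{pmatrix}.
\]
Both matrices are diagonally dominant, so the vectors exist.

By Lemma~\ref{geom}(c), the only blocks from different faces that can be adjacent are those of $z_1,z_2$ and those of $w_1,w_2$. So we have a realization. Apart from these, blocks at distance $2$ and not in a common face are those of $z_i,u_j$ when $\Psi=1$, and those of $w_i,u_j$ when $\Phi=1$, where $i\neq j$. Since $\lle z_i,u_j\rre=(1-\Psi)/2$ and $\lle w_i,u_j\rre=(1-\Phi)/2$, the realization is clean.

Now let a third face share any corner with the pair. Name the vectors of the faces $P_i$ containing this corner relative to it. Cleanliness gives
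\[
\alpha=-\tfrac12\sum c_iz_i,\qquad\beta=-\tfrac12\sum c_i'w_i,
\]
with sums over these faces. Here $c_i=\lle x,x_i\rre$ if $q_i=q$ and $c_i=0$ otherwise, while $c_i'=\lle y,y_i\rre$ if $p_i=p$ and $c'_i=0$ otherwise. All coefficients lie in $[0,1]$, which gives the norm bounds. If at most one face contains the corner, then $\lle\alpha,\beta\rre\leq0$. Otherwise
\[
4\lle\alpha,\beta\rre=-\tfrac12(c_1c_1'+c_2c_2')+a(c_1c_2'+c_2c_1').
\]
If $a>0$, then by symmetry we may assume $p_1=p_2$. Then $c_ic_j'\neq0$ implies $c_i'=1$, so $c_ic_j'\leq c_ic_i'$. As $a\leq\frac12$, we again get $\lle\alpha,\beta\rre\leq0$.
\end{proof}

\begin{lem}\label{small}
Every small tile has a realization.
\end{lem}

\begin{proof}
Lemmas~\ref{attach} and~\ref{pair} cover tiles with at most three faces. For four faces we first treat three configurations.

\textbf{(A)} \emph{All four faces share a corner.} Write $z_i=-\frac12x_i+\tilde z_i$ and $w_i=-\frac12y_i+\tilde w_i$ as before. We need the $z_i$ to be orthonormal, the $w_i$ to be orthonormal, and $\lle\tilde z_i,\tilde w_i\rre=-\frac12$. The Gram matrix of the $x_i$ is $(J+E)/2$, where $E$ is the matrix of the equivalence relation $p_i=p_j$. Put $G=\frac23(I-\frac14J)\geq0$. Then
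\[
I-\tfrac18(J+E)-G=\tfrac1{24}(8I+J-3E)\geq0.
\]
Positivity is clear if all classes have size at most $2$, or if there is only one class. For classes of sizes $3$ and $1$, the form $8I+J-3E$ equals $6(s^2+st+t^2)$ on $(s,s,s,t)$ and is $8I$ on the complement.

Take vectors $g_i$ with Gram matrix $G$. Obtain $\tilde z_i$ from $g_i$, and $\tilde w_i$ from $-g_i$, by adding vectors in two further orthogonal spaces to make up the required Gram matrices. Then $\lle\tilde z_i,\tilde w_i\rre=-G_{ii}=-\frac12$.

\textbf{(B)} \emph{Two faces are attached to different corners of a pair.} Attach each of them by Lemma~\ref{attach}(i). Their new blocks can meet only at a common branch vertex, and by Lemma~\ref{geom}(a) there is at most one. So at most one more condition $z\perp z'$ is needed. We have $\|z_0\|\leq\|z-z_0\|$ and $\|z_0'\|\leq\|z'-z_0'\|$. Hence the two new planes can be positioned so that $\lle z-z_0,z'-z_0'\rre=-\lle z_0,z_0'\rre$.

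\textbf{(C)} \emph{Two pairs share a corner which, in one of them, is not contained in a face.} Apply Lemma~\ref{amalgam}.

Any tile not of type (C) is obtained from a pair $\{P_1,P_2\}$ by attaching $P_3$ along a corner $X,Y$, and then $P_4$ along a corner $\kappa$. Suppose that $\kappa$ lies in $P_3$. As we are not in case (C), we may assume that $X,Y$ lie in $P_1$. We are then in case (A), or in case (B) for the pair $\{P_1,P_3\}$. If $\kappa$ lies in $\{P_1,P_2\}$ but not in $P_3$, we are in case (B).

Otherwise, up to symmetry, $\kappa$ consists of the block $Z_z$ of $P_3$ and a block $B\neq Y$ of the pair with $q\in B$. If $B$ and $X$ lie in a common face, say $P_1$, we are in case (B) for $\{P_1,P_3\}$.

In the remaining case $H_B\perp H_X\oplus H_Y$, and at most one of $P_1,P_2$ contains the corner $X,Y$. So we can attach $P_3$ with $\|\alpha\|,\|\beta\|\leq\frac12$. Use primes for the data of $P_4$, with $x'\in H_B$. The vertex $q'$ lies in no block of the first three faces other than $Z_z$ and possibly $Z_u$. Therefore
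\[
\|\alpha'\|\leq|\lle x',u\rre|=|\lle x',w_0\rre|\leq\frac{\|\beta\|}{2(1-\|\beta\|^2)}\leq\frac13.
\]
The blocks at $p'$ belong to the pair, so $\|\beta'\|^2\leq\|z_0\|^2\leq\frac13$. Now Lemma~\ref{attach}(iii) applies.
\end{proof}

\subsection{Merging}
Let a tile $T$ be a union of small tiles. Call a corner of $T$ \emph{mixed} if it is not contained in one of these small tiles. A realization of $T$ is \emph{good} if it has the following two properties.
\begin{itemize}
\item If $\df T\leq1$, it is clean.
\item If $\df T=2$, then $\|\Pi_q|_{H_X}\|\leq\frac12$ for every mixed corner $X,Y$ and every vertex $q\in Y\setminus X$.
\end{itemize}
Small tiles have good realizations, by Lemmas~\ref{pair} and~\ref{small}. In a clean realization, the norms in the second property are zero.

\begin{lem}\label{merge}
Let $\cU$ be an inclusion-minimal mergeable family of unions of small tiles, each with a good realization. Then its union $U$ is a tile and has a good realization.
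\end{lem}

\begin{proof}
By \eqref{submod}, the least value of $\delta$ on non-empty subsets of $U$ is attained on the union of a subfamily. If it were less than $\delta(U)$, this subfamily would be proper and mergeable. So $U$ is a tile.

\textbf{Two members.} The members $T,T'$ share a corner. Distinct small tiles share at most one block, so the corner is mixed in one of the members, say $T$. We have $\df T\geq1$ and $\df U=\df T+\df T'+1\leq3$. If $\df T=2$, then $T'$ is a single and we use Lemma~\ref{attach}(ii). If $\df T=1$, we use Lemma~\ref{amalgam}.

Goodness has to be checked only when $\df T=1$ and $T'$ is a single $P$. The spaces of $Z_z$ and $Z_w$ then project to the space of $T$ with norm $\frac12$. Let $B,B'$ be a mixed corner of $U$, and let $q'\in B'\setminus B$. If both blocks belong to $T$, then by cleanliness only a new block at $q'$ contributes to $\Pi_{q'}|_{H_B}$. There is at most one, and it is $Z_z$ or $Z_w$. If $B$ is new, then it is $Z_z$ or $Z_w$, and all blocks at $q'$ belong to $T$. If $B'$ is new, then all blocks at $q'$ are new, and $H_B$ is orthogonal to their spaces. In each case the norm is at most $\frac12$.

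\textbf{At least three members.} By minimality, $\cU$ is separated, and every cap satisfies (i)--(iii) of Lemma~\ref{caps} with $\cW=\cU$. In particular, a cap cannot be prolonged, since its ends are not shared.

No admissible gallery has ends at distance at most $1$, because a shortest one would properly contain a cap. For the same reason, every admissible gallery of length at least $2$ with ends at distance $2$ is a cap. So Lemmas~\ref{memory} and~\ref{glue} apply, and the spaces $H_Z\otimes1$, with the form $K$, realize $U$. This realization is good if $\df U=3$ or if there are no caps.

Suppose that $\df U=2$. By Lemma~\ref{caps}, the steps of any cap are exactly the members with at most three shared blocks. So all caps have the same sequence of tiles and interior joints, up to reversal. Take a mixed corner $X,Y$ and $q\in Y\setminus X$. If no cap goes from $X$ to a block at $q$, the required bound is inherited from a member of $\cU$.

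Otherwise $X$ belongs only to $T_1$, and $Y$ is not a block of $T_1$. So only caps contribute. For $h\in H_X$, the component of $\Pi_qh$ in the last block of a cap is
\[
\lle M_r\cdots M_11,1\rre\;c_r\cdots c_1h.
\]
Some step is a single, so the scalar factor lies in $[0,\frac12]$. If $T_r$ is not a single, this factor does not depend on the last block, and the maps $c_r$ are projections to orthogonal spaces. If $T_r$ is a single, only one last block is possible, by Lemma~\ref{caps}(ii). In both cases $\|\Pi_qh\|\leq\frac12\|h\|$.

Finally, suppose that $\df U=1$ and there is a cap. By Lemma~\ref{caps}(iii), it is a $4$-fan. Choose single steps $T_i,T_j$ with $i<j$ and no single step between them. We now use a different system of couplings. Take $\Omega_Z=\{+,-\}$ for all $Z$, with the diagonal coupling on non-single tiles. Arrange that $A(T_i,Z_i,v_i)=\{+\}$ and $A(T_j,Z_{j-1},v_{j-1})=\{-\}$.

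We claim that every gallery of length at least $2$ with ends within distance $2$ now has weight zero. Such a gallery cannot have length $2$ or $3$, as it would be a cap or a forbidden $3$-fan. By the list of shared blocks, every longer gallery has length $4$, and has the tiles and interior joints of our cap, up to reversal. It is admissible, because a forbidden fan in it would also occur in the cap. So it is itself a cap, hence a $4$-fan, and it has the same steps through $T_i$ and $T_j$. Its weight is therefore zero. Lemma~\ref{glue} now gives a clean realization of $U$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{partition}]
Start from the partition into small tiles, and use the random procedure of Section~\ref{gluesec} to merge inclusion-minimal mergeable families. By Lemma~\ref{merge}, every set produced is a tile with a good realization. By \eqref{six}, it has at most $9/\eps$ faces. The limiting partition has an invariant law and no mergeable subfamily.
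\end{proof}

\end{document}
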